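\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Til}{\mathsf{T}}
\newcommand{\Cost}{\mathsf{N}}
\newcommand{\co}{\mathsf{conv}}
\newcommand{\coo}{\mathsf{conv}^\circ}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\Rder}{\mathsf{R}}
\newcommand{\lotimes}{\otimes^{\mathsf{L}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
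\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gldim}{gl.dim}

\begin{document}

\title{Tilting bundles on flag varieties in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every flag variety $G/P$ of a split semisimple group carries an equivariant tilting bundle defined over the integers, and deduce that every projective homogeneous variety over any field has a tilting bundle. The endomorphism algebra of this bundle has global dimension equal to the dimension of the variety. In particular, Orlov's conjecture on the Rouquier dimension holds for all these varieties. The bundle is built from tilting objects in van der Kallen's highest weight category of modules over a Borel subgroup.
\end{abstract}

\maketitle

\section{Introduction}

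\subsection{Tilting bundles}

Let $X$ be a smooth projective variety over a field. A vector bundle $\cT$ on $X$ is called \emph{tilting} if it generates the derived category of $X$ and $\Ext^n(\cT,\cT)=0$ for $n>0$. Such a bundle identifies $\Db\Coh(X)$ with the bounded derived category of the finite dimensional algebra $\End(\cT)$. The first examples were found by Beilinson~\cite{beilinson} on projective spaces, and by Kapranov~\cite{kapranov} on complex quadrics and flag varieties of type $\mathbf{A}$. Since then it has been expected that every complex flag variety $G/P$ has a full strong exceptional collection of vector bundles, and hence a tilting bundle; see~\cite{bohning,kp} for forms of this conjecture.

To our knowledge, tilting bundles have so far been obtained only for particular varieties or families. Grassmannians were treated in all characteristics by Buchweitz--Leuschke--Van den Bergh~\cite{blv}, and over $\Z$ by Efimov~\cite{efimov}. The Cayley plane was treated by Faenzi--Manivel~\cite{fm}. In positive characteristic the Frobenius direct image of the structure sheaf is a natural candidate, but it fails already for Grassmannians of planes~\cite{rsv}. The best general result is due to Samokhin--van der Kallen~\cite{svdk}, who construct full exceptional collections on all $G/P$ over $\Z$. Their objects are defined as complexes, and their theorem does not assert the vanishing of higher extensions needed for tilting.

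In this paper we prove the existence of tilting bundles in general.

\begin{thm}
\label{thm:main}
Let $G$ be a split, simply connected, semisimple group scheme over $\Z$, and let $P \subset G$ be a standard parabolic subgroup. There exists a $G$-equivariant vector bundle $\cT$ on $G/P$ with the following properties, for every commutative ring $R$.
\begin{enumerate}
\item
The bundle $\cT_R$ is a tilting bundle on $(G/P)_R$.
\item
For every dominant character $\eta$ of $P$ we have
\[
\Ext^n(\cT_R, \cT_R \otimes \cO(\eta))=0 \qquad \text{for $n>0$.}
\]
Moreover $\Hom(\cT,\cT \otimes \cO(\eta))$ is free of finite rank over $\Z$, and its formation commutes with base change to $R$.
\end{enumerate}
\end{thm}

The bundle $\cT$ is a direct sum of $|W|/|W_P|$ homogeneous bundles, where $W$ and $W_P$ are the Weyl groups of $G$ and $P$. Its construction is uniform in the root system.

\subsection{Projective homogeneous varieties}

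Let $k$ be a field. By a \emph{projective homogeneous variety} over $k$ we mean a $k$-variety $X$ with an action of a semisimple $k$-group $H$ such that $X_{\overline{k}}$ is equivariantly isomorphic to the quotient of $H_{\overline{k}}$ by a smooth parabolic subgroup. The group $H$ may be an inner or an outer form, and $X$ need not have a rational point.

\begin{thm}
\label{thm:homogeneous}
Let $X$ be a projective homogeneous variety of dimension $d$ over a field $k$. Then $X$ has a tilting bundle $\cE$ such that:
\begin{enumerate}
\item
the algebra $\End(\cE)$ has global dimension $d$;
\item
the structure sheaf of the diagonal in $X \times X$ has a resolution of length $d$ by direct summands of finite direct sums of copies of $\cE \boxtimes \cE^\vee$.
\end{enumerate}
The Rouquier dimension of $\Db\Coh(X)$ is equal to $d$.
\end{thm}

Orlov~\cite{orlov} conjectured that the last assertion holds for every smooth projective variety. The passage to it from the vanishing in Theorem~\ref{thm:main}(2) follows Ballard--Favero~\cite{bf}. The same vanishing shows that the anticanonical cone over any flag variety has a noncommutative crepant resolution; see Proposition~\ref{prop:nccr}.

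\subsection{Relation with the exotic t-structure}

Our starting point is the work of Mautner--Riche~\cite{mr} on equivariant coherent sheaves on $T^*(G/B)$, which contains the following three steps.
\begin{enumerate}
\item[(a)]
The heart of Bezrukavnikov's exotic t-structure is a graded highest weight category~\cite[\S 3.5]{mr}.
\item[(b)]
Under mild assumptions on the characteristic, costandard filtrations are preserved by tensoring with $G$-modules that have a good filtration~\cite[\S\S 4.4--4.5]{mr}.
\item[(c)]
Applying (b) to the regular representation shows that higher extensions from standard to costandard objects still vanish after the equivariance is forgotten~\cite[\S 4.5]{mr}.
\end{enumerate}
Vanishing statements on a cotangent bundle do not restrict formally to its zero section. We therefore run the same three steps on the zero section itself, where equivariant coherent sheaves are simply $B$-modules. There the counterpart of (a) is a theorem of van der Kallen~\cite{vdk1}, and that of (b) follows from a theorem of Mathieu~\cite{mathieu} conjectured by Polo~\cite{polo}. Both hold in every characteristic, and they are the deep inputs of this paper.

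What we add is the use of the \emph{tilting} objects of this highest weight category. We construct them over $\Z$ and as $P$-modules, by a variant of Ringel's universal extensions~\cite{ringel}. We then show that those attached to Steinberg's weights~\cite{steinberg} generate the derived category of $G/P$.

\subsection{Relation with exceptional collections}

The theorems of van der Kallen and Mathieu, together with Steinberg's weights, are also the basis of~\cite{svdk}, and the idea of applying them to $\Db\Coh(G/P)$ belongs to that paper. There the costandard modules are modified so as to become semi-orthogonal. Here they are modified so as to kill higher extensions, a process which never leaves the category of modules. We do not prove that the indecomposable summands of $\cT$ are exceptional in characteristic $0$. So the conjecture on full \emph{strong exceptional} collections is not settled here.

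\subsection{Contents}

Section~\ref{sec:definitions} fixes notation and states the results on $B$-modules that we quote. Section~\ref{sec:properties} derives the properties of standard and costandard modules needed later. In Section~\ref{sec:tilting} we construct tilting $P$-modules over $\Z$ and prove Theorem~\ref{thm:main}. Section~\ref{sec:applications} contains the proof of Theorem~\ref{thm:homogeneous} and the application to cones. Elementary facts on base change are collected in Appendix~\ref{sec:appendix}.

\section{Definitions}
\label{sec:definitions}

\subsection{Notation}
\label{ss:notation}

Let $G$ be as in Theorem~\ref{thm:main}, with a split maximal torus $T$ contained in a Borel subgroup $B$. We write $\bX$ for the character lattice of $T$ and $\Phi$ for the root system. As in~\cite{jantzen}, the roots of $B$ are the \emph{negative} ones. Let $\bX^+$ be the set of dominant weights, and $S \subset W$ the set of simple reflections. For $s \in S$ we denote by $\alpha_s$, $\varpi_s$ and $P_s$ the corresponding simple root, fundamental weight and minimal parabolic subgroup. The Bruhat order on $W$ is denoted $\leq$, and $w_0$ is the longest element.

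We fix $I \subset S$, and let $P \supset B$ be the associated parabolic subgroup, with Weyl group $W_I$. We set
\[
\bX_I^- := \{\lambda \in \bX \mid \langle \lambda, \alpha_s^\vee \rangle \leq 0 \text{ for all } s \in I\}.
\]
For $\lambda \in \bX$, the unique element of $W_I\lambda \cap \bX_I^-$ is denoted $\lambda^I$.

The letter $\F$ always stands for an algebraically closed field, of arbitrary characteristic. When we work over a fixed $\F$ we use the same symbols $G$, $B$, $P$ for the base changes of these groups. Modules are then finite dimensional unless otherwise stated, and $\Rep(H)$ is the category of such $H$-modules. We write $\F_\lambda$ for the $B$-module of dimension one and weight $\lambda$, and $\Cost(\mu):=\Ind_B^G(\F_\mu)$ for $\mu \in \bX^+$. A \emph{good filtration} of a $G$-module is one whose subquotients are of the form $\Cost(\mu)$.

A $P$-module $M$ defines a $G$-equivariant vector bundle $\cL(M)$ on $G/P$. For a character $\eta$ we write $\cO(\eta)$ for this bundle, and similarly on $G/B$. By Kempf's vanishing theorem and the tensor identity, $\Rder\Ind_B^P(M) \cong M$ for any $P$-module $M$. Hence for $P$-modules $M,N$ we have
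\begin{equation}
\label{eqn:P-B}
\Ext^n_P(M,N) \cong \Ext^n_B(M,N), \qquad H^n(G/P,\cL(M)) \cong \Rder^n\Ind_B^G(M),
\end{equation}
see~\cite[\S\S II.4.6--II.4.7]{jantzen}.

\subsection{An order on weights}
\label{ss:order}

For $\lambda \in \bX$, let $\co(\lambda)$ be the set of elements of $\lambda+\Z\Phi$ lying in the convex hull of $W\lambda$, and set $\coo(\lambda):=\co(\lambda) \smallsetminus W\lambda$. Choose a $W$-invariant Euclidean norm $|\cdot|$ on $\bX \otimes \mathbb{R}$. Then $|\nu|<|\lambda|$ for $\nu \in \coo(\lambda)$.

We fix a total order $\leq$ on $\bX$ such that $\nu<\lambda$ in each of the following cases:
\begin{itemize}
\item
$|\nu|<|\lambda|$;
\item
$\nu \in W\lambda$ and $\nu-\lambda$ is a nonzero sum of positive roots.
\end{itemize}
The ordered set $(\bX,\leq)$ is isomorphic to $\Z_{\geq 0}$. Note that the dominant weight is the \emph{smallest} element of its $W$-orbit. More generally, if $\mu \in \bX^+$ and $y \leq w$ in $W$, then $y\mu \leq w\mu$. Note also that $\lambda^I$ is the largest element of $W_I\lambda$.

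\subsection{Reminder on tilting bundles}
\label{ss:reminder}

Let $X$ be a projective scheme over a commutative ring. A vector bundle $\cT$ on $X$ is a \emph{generator} if every $\cF \in \Dqc(X)$ with $\Rder\Hom(\cT,\cF)=0$ is zero. This holds as soon as the thick subcategory generated by $\cT$ contains all the powers of some ample line bundle. The bundle $\cT$ is \emph{tilting} if it is a generator and $\Ext^n(\cT,\cT)=0$ for $n>0$. In this case $\Rder\Hom(\cT,-)$ identifies $\Dqc(X)$ with the derived category of right $\End(\cT)$-modules, and perfect complexes correspond on the two sides.

Suppose that the base ring is a finitely generated $\F$-algebra and that $X$ is smooth over $\F$. Then $\End(\cT)$ has finite global dimension for any tilting bundle $\cT$; see~\cite[Theorem~7.6]{hvdb}.

\subsection{Standard and costandard $B$-modules}
\label{ss:standard}

In this subsection we work over $\F$. For $w \in W$, let $X_w \subset G/B$ be the closure of $BwB/B$, and let $\partial X_w$ be the reduced union of the $X_y$ with $y<w$. Given $\lambda \in \bX$, write $\lambda=w\mu$ with $\mu \in \bX^+$ and $w$ of minimal length, and set
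\begin{gather*}
\nabla(\lambda):=H^0(X_w,\cO(\mu)), \qquad Q(\lambda):=\ker\bigl(\nabla(\lambda) \to H^0(\partial X_w,\cO(\mu))\bigr), \\
\Delta(\lambda):=Q(-\lambda)^*.
\end{gather*}
We call $\nabla(\lambda)$ \emph{costandard} and $\Delta(\lambda)$ \emph{standard}.\footnote{In~\cite{vdk1,vdk2} the module $\nabla(\lambda)$ is denoted $P(\lambda)$ and called a dual Joseph module, and $Q(\lambda)$ is called a minimal relative Schubert module. We have translated the statements of these references into the sign conventions of~\S\ref{ss:notation}.} A filtration with costandard subquotients is called an \emph{excellent filtration}. For $\mu \in \bX^+$ we have $\nabla(\mu)=\F_\mu$ and $\nabla(w_0\mu)=\Cost(\mu)$.

The next proposition collects standard consequences of the theory of Schubert varieties; see~\cite[Chapter~II.14]{jantzen} and~\cite[Chapter~2]{vdk2}.

\begin{prop}
\label{prop:schubert}
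Let $\mu \in \bX^+$, let $w \in W$ be arbitrary, and set $\lambda=w\mu$.
\begin{enumerate}
\item
\label{it:demazure}
We have $H^0(X_w,\cO(\mu)) \cong \nabla(\lambda)$. For $s \in S$, the complex $\Rder\Ind_B^{P_s}\nabla(\lambda)$ is isomorphic to $\nabla(s\lambda)$ if $sw>w$, and to $\nabla(\lambda)$ if $sw<w$.
\item
\label{it:weights}
The weights of $\nabla(\lambda)$ and $\Delta(\lambda)$ belong to $\co(\lambda)$, and $\lambda$ has multiplicity one in both. The only weight of $\Delta(\lambda)$ in $W\lambda$ is $\lambda$. The weights of $\nabla(\lambda)$ in $W\lambda$ are the $y\mu$ with $y \leq w$.
\end{enumerate}
\end{prop}

In particular, all the weights of $\nabla(\lambda)$ and $\Delta(\lambda)$ are $\leq \lambda$. We will rely on the following two theorems, which hold in every characteristic.

\begin{thm}[van der Kallen, {\cite[Theorem~2.20]{vdk1}}; see also {\cite[\S 3.2]{vdk2}}]
\label{thm:vdk}
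For $\lambda,\nu \in \bX$ we have
\[
\Ext^n_B(\Delta(\lambda),\nabla(\nu)) = H^n(B, Q(-\lambda) \otimes \nabla(\nu)) =
\begin{cases}
\F & \text{if $\lambda=\nu$ and $n=0$;} \\
0 & \text{otherwise.}
\end{cases}
\]
\end{thm}

\begin{thm}[Mathieu, \cite{mathieu}; see also {\cite[Theorem~5.4.7]{vdk2}}]
\label{thm:mathieu}
If $\eta \in \bX^+$ and if the $B$-module $N$ has an excellent filtration, then $\F_\eta \otimes N$ has an excellent filtration.
\end{thm}

We say that a $B$-module $M$ is \emph{tilting} if it has an excellent filtration and
\[
\Ext^n_B(M,\nabla(\nu))=0 \qquad \text{for all $n>0$ and $\nu \in \bX$.}
\]
A $P$-module is called tilting if it is tilting as a $B$-module.

\section{Properties of standard and costandard modules}
\label{sec:properties}

Throughout this section we work over a fixed field $\F$.

\subsection{Bounds on weights}

For $Y \subset \bX$, let $D_Y \subset \Db\Rep(B)$ be the full triangulated subcategory of complexes whose cohomology modules have all their weights in $Y$. We write $D_{\leq\lambda}$ and $D_{<\lambda}$ when $Y$ is $\{\nu \mid \nu \leq \lambda\}$ and $\{\nu \mid \nu<\lambda\}$ respectively.

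\begin{lem}
\label{lem:generation}
Let $Y$ be one of the sets $\co(\lambda)$, $\{\nu \mid \nu \leq \lambda\}$, $\{\nu \mid \nu<\lambda\}$. Then $D_Y$ is generated as a triangulated category by the $\Delta(\nu)$ with $\nu \in Y$, and also by the $\nabla(\nu)$ with $\nu \in Y$.
\end{lem}

\begin{proof}
The category $D_Y$ is generated by the $\F_\nu$ with $\nu \in Y$. For such $\nu$, each of $\Delta(\nu)$ and $\nabla(\nu)$ has $\F_\nu$ as a composition factor of multiplicity one. Its other composition factors are of the form $\F_\kappa$ with $\kappa \in Y$ and $\kappa<\nu$. The claim follows by induction on $\nu$.
\end{proof}

\begin{lem}
\label{lem:top-weight}
Fix bases of the lines $\Delta(\lambda)_\lambda$ and $\nabla(\lambda)_\lambda$. For $C \in D_{\leq\lambda}$ and $n \in \Z$, passing to $\lambda$-weight spaces induces isomorphisms
\[
\Hom(\Delta(\lambda),C[n]) \cong H^n(C)_\lambda, \qquad \Hom(C,\nabla(\lambda)[n]) \cong \bigl(H^{-n}(C)_\lambda\bigr)^*.
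\]
\end{lem}

\begin{proof}
Both maps are morphisms of cohomological functors. By Lemma~\ref{lem:generation} it is enough to check the first on the objects $\nabla(\nu)$ and the second on the objects $\Delta(\nu)$, for $\nu \leq \lambda$. If $\nu<\lambda$ both sides vanish, by Theorem~\ref{thm:vdk}. If $\nu=\lambda$, we have to show that a nonzero morphism $\Delta(\lambda) \to \nabla(\lambda)$ is nonzero on $\Delta(\lambda)_\lambda$. Otherwise its image $J$ would belong to $D_{<\lambda}$. But then $\Hom(\Delta(\lambda),J)=0$ by Lemma~\ref{lem:generation} and Theorem~\ref{thm:vdk}, which is absurd.
\end{proof}

\begin{lem}
\label{lem:ext-nabla}
We have $\Ext^n_B(\nabla(\lambda),\nabla(\nu))=0$ for all $n>0$, unless $\nu \in \coo(\lambda)$.
\end{lem}

\begin{proof}
Assume that $\nu \notin \coo(\lambda)$. It suffices to prove that $\Ext^n_B(\F_\kappa,\nabla(\nu))=0$ for $n>0$ and $\kappa \in \co(\lambda)$. If $\kappa \in \coo(\lambda)$, then $\co(\kappa) \subset \coo(\lambda)$ does not contain $\nu$. So these groups vanish for \emph{all} $n$, by Lemma~\ref{lem:generation} and Theorem~\ref{thm:vdk}. If $\kappa \in W\lambda$, then the composition factors of $\Delta(\kappa)$ other than $\F_\kappa$ are of the kind just considered. Hence $\Ext^n_B(\F_\kappa,\nabla(\nu)) \cong \Ext^n_B(\Delta(\kappa),\nabla(\nu))$, which vanishes for $n>0$.
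\end{proof}

\subsection{Extensions of degree at least two}

The following lemma is the reason why our construction produces modules rather than complexes.

\begin{lem}
\label{lem:ext2}
Let $M$ be a $B$-module and let $\lambda \in \bX$. Assume that $\Ext^n_B(M,\nabla(\nu))=0$ for all $n>0$ and all $\nu>\lambda$. Then $\Ext^n_B(M,\nabla(\lambda))=0$ for $n \geq 2$.
\end{lem}

\begin{proof}
We claim that for every $\kappa \geq \lambda$ there is a distinguished triangle
\begin{equation}
\label{eqn:triangle}
M' \to M \to C \xrightarrow{[1]}
\end{equation}
in which $C \in D_{\leq\kappa}$ and $M'$ is a module filtered by modules $\Delta(\nu)$ with $\nu>\kappa$. For any such triangle, Theorem~\ref{thm:vdk} and Lemma~\ref{lem:top-weight} give
\begin{equation}
\label{eqn:ext-weight}
\Ext^n_B(M,\nabla(\kappa)) \cong \Hom(C,\nabla(\kappa)[n]) \cong \bigl(H^{-n}(C)_\kappa\bigr)^*.
\end{equation}

We prove the claim by descending induction on $\kappa$. If $\kappa$ is larger than all the weights of $M$, we take $M'=0$. Now suppose given~\eqref{eqn:triangle} for some $\kappa>\lambda$. By our assumption and~\eqref{eqn:ext-weight}, we have $H^n(C)_\kappa=0$ for $n \neq 0$. Lemma~\ref{lem:top-weight} therefore provides a morphism
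\[
\Delta(\kappa) \otimes H^0(C)_\kappa \to C
\]
which induces an isomorphism on the $\kappa$-weight spaces of all cohomology modules. Its cone $C'$ belongs to $D_{<\kappa}$. By the octahedral axiom, the cocone of the composition $M \to C \to C'$ is an extension of $\Delta(\kappa) \otimes H^0(C)_\kappa$ by $M'$. This proves the claim for the predecessor of $\kappa$.

Finally, take $\kappa=\lambda$. As $C$ is the cone of a morphism of modules, its cohomology lies in degrees $-1$ and $0$. The lemma now follows from~\eqref{eqn:ext-weight}.
\end{proof}

\begin{remark}
If $M$ is tilting, the induction above can be continued until $C=0$. So $M$ also has a filtration by standard modules, and our terminology agrees with the usual one for highest weight categories.
\end{remark}

\subsection{Induction to parabolic subgroups}

\begin{lem}
\label{lem:parabolic}
For $\lambda \in \bX$, the $B$-module $\nabla(\lambda^I)$ extends to a $P$-module, and
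\[
\Rder\Ind_B^P \nabla(\lambda) \cong \nabla(\lambda^I).
\]
Consequently, $\Ext^n_B(M,\nabla(\lambda)) \cong \Ext^n_B(M,\nabla(\lambda^I))$ for every $P$-module $M$ and every $n$.
\end{lem}

\begin{proof}
Write $\lambda=w\mu$ with $\mu \in \bX^+$, and let $w'$ be the longest element of $W_Iw$. Then $w'\mu=\lambda^I$. The variety $X_{w'}$ is $P$-stable, so $\nabla(\lambda^I)$ is a $P$-module, and $\Rder\Ind_B^P\nabla(\lambda^I) \cong \nabla(\lambda^I)$.

For $s \in I$ and any $B$-module $N$, transitivity of induction shows that $\Rder\Ind_B^P$ takes the same value on $N$ and on $\Rder\Ind_B^{P_s}N$. One passes from $w$ to $w'$ by left multiplications by elements of $I$, each of which increases the length. Hence Proposition~\ref{prop:schubert}\eqref{it:demazure} gives $\Rder\Ind_B^P\nabla(\lambda) \cong \Rder\Ind_B^P\nabla(\lambda^I)$. The last assertion follows from Frobenius reciprocity and~\eqref{eqn:P-B}.
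\end{proof}

\subsection{Tensor products with $G$-modules}

The following consequence of Theorem~\ref{thm:mathieu} is well known.

\begin{lem}
\label{lem:tensor}
If $V$ is a $G$-module with a good filtration and $N$ is a $B$-module with an excellent filtration, then $V \otimes N$ has an excellent filtration.
\end{lem}

\begin{proof}
We may assume that $N=\nabla(w\mu)$ with $\mu \in \bX^+$, and we argue by induction on the length of $w$. A good filtration is an excellent filtration, so the case $w=1$ is Theorem~\ref{thm:mathieu}. If $sw>w$, Proposition~\ref{prop:schubert}\eqref{it:demazure} and the tensor identity give
\[
V \otimes \nabla(sw\mu) \cong \Rder\Ind_B^{P_s}\bigl(V \otimes \nabla(w\mu)\bigr).
\]
By the same proposition, $\Rder\Ind_B^{P_s}$ sends modules with an excellent filtration to modules with an excellent filtration. This completes the induction.
\end{proof}

\section{Tilting modules and tilting bundles}
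\label{sec:tilting}

\subsection{Construction over the integers}

In this subsection $B$ and $P$ are group schemes over $\Z$. A \emph{$P$-lattice} is a $P$-module which is free of finite rank over $\Z$, and similarly for $B$. We write $M_\F:=M \otimes \F$.

\begin{lem}
\label{lem:integral-nabla}
For $\lambda \in \bX_I^-$ there exists a $P$-lattice $\nabla_\Z(\lambda)$ such that $\nabla_\Z(\lambda)_\F \cong \nabla(\lambda)$ for every $\F$.
\end{lem}

\begin{proof}
Write $\lambda=w\mu$ with $\mu \in \bX^+$, and choose a reduced expression $w=s_1 \cdots s_m$. Start from the $B$-lattice of rank one and weight $\mu$. Apply successively the functors $\Ind_B^{P_{s_m}}, \dots, \Ind_B^{P_{s_1}}$, restricting to $B$ each time, and then apply $\Ind_B^P$. Over any $\F$, the corresponding higher derived functors vanish at each step and the final result is $\nabla(\lambda)$, by Proposition~\ref{prop:schubert}\eqref{it:demazure} and Lemma~\ref{lem:parabolic}. By Lemma~\ref{lem:coh-base-change}, each step therefore produces a lattice and commutes with base change.
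\end{proof}

\begin{prop}
\label{prop:construction}
For $\lambda \in \bX_I^-$ there exists a $P$-lattice $\Til(\lambda)$ with the following properties.
\begin{enumerate}
\item
\label{it:filtration}
There is a surjection $\Til(\lambda) \to \nabla_\Z(\lambda)$ whose kernel is filtered by lattices $\nabla_\Z(\nu)$ with $\nu \in \coo(\lambda) \cap \bX_I^-$.
\item
For every $\F$, the module $\Til(\lambda)_\F$ is tilting.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\nu_1>\nu_2>\dots>\nu_r$ be the elements of $\coo(\lambda)$. We will construct $P$-lattices $M_0=\nabla_\Z(\lambda), M_1, \dots, M_r$. If $\nu_j \in \bX_I^-$ then $M_j$ will be an extension of $M_{j-1}$ by a direct sum of copies of $\nabla_\Z(\nu_j)$, and otherwise $M_j$ will be $M_{j-1}$. We will arrange that, for every $\F$,
\begin{equation}
\label{eqn:induction}
\Ext^n_{B_\F}\bigl((M_j)_\F,\nabla(\nu)\bigr)=0 \qquad \text{for $n>0$ and $\nu \notin \{\nu_{j+1},\dots,\nu_r\}$.}
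\end{equation}
The lattice $\Til(\lambda):=M_r$ then has the required properties.

For $j=0$, condition~\eqref{eqn:induction} is Lemma~\ref{lem:ext-nabla}. Suppose that $M:=M_{j-1}$ has been constructed, and set $\kappa:=\nu_j$. By the induction hypothesis we have
\begin{equation}
\label{eqn:above}
\Ext^n_{B_\F}(M_\F,\nabla(\nu))=0 \qquad \text{for $n>0$ and $\nu>\kappa$.}
\end{equation}

If $\kappa \notin \bX_I^-$, then $\kappa^I>\kappa$. Since $M_\F$ is a $P_\F$-module, Lemma~\ref{lem:parabolic} and~\eqref{eqn:above} show that $\Ext^n_{B_\F}(M_\F,\nabla(\kappa))=0$ for $n>0$. So $M_j:=M$ satisfies~\eqref{eqn:induction}.

Now assume that $\kappa \in \bX_I^-$. By~\eqref{eqn:above} and Lemma~\ref{lem:ext2}, we have $\Ext^n_{B_\F}(M_\F,\nabla(\kappa))=0$ for $n \geq 2$ and every $\F$. By Lemma~\ref{lem:ext-nabla}, the higher self-extensions of $\nabla(\kappa)$ vanish for every $\F$. Using Lemma~\ref{lem:ext-base-change}, we deduce that
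\[
\Ext^n_P(M,\nabla_\Z(\kappa))=0 \ \text{ for $n \geq 2$}, \qquad \Ext^n_P(\nabla_\Z(\kappa),\nabla_\Z(\kappa))=0 \ \text{ for $n \geq 1$},
\]
and that the abelian group $\Ext^1_P(M,\nabla_\Z(\kappa))$ is finitely generated. A family of $m$ generators of this group defines an extension of $P$-lattices
\[
0 \to \nabla_\Z(\kappa)^{\oplus m} \to M_j \to M \to 0
\]
for which the connecting map
\[
\Hom_P\bigl(\nabla_\Z(\kappa)^{\oplus m},\nabla_\Z(\kappa)\bigr) \to \Ext^1_P(M,\nabla_\Z(\kappa))
\]
is surjective. The long exact sequence shows that $\Ext^n_P(M_j,\nabla_\Z(\kappa))=0$ for all $n>0$. By Lemma~\ref{lem:ext-base-change} again, \eqref{eqn:induction} holds for $\nu=\kappa$.

It remains to consider $\nu \notin \{\nu_j,\dots,\nu_r\}$. The set $\coo(\kappa)$ is contained in $\{\nu_{j+1},\dots,\nu_r\}$, so it does not contain $\nu$. By Lemma~\ref{lem:ext-nabla} we have $\Ext^n_{B_\F}(\nabla(\kappa),\nabla(\nu))=0$ for $n>0$. The same vanishing holds for $M_\F$ in place of $\nabla(\kappa)$, by induction. Hence it holds for $(M_j)_\F$.
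\end{proof}

\subsection{Forgetting the equivariance}

In this subsection and the next we work over a fixed $\F$. The proof of the following proposition is modeled on~\cite[\S 4.5]{mr}.

\begin{prop}
\label{prop:vanishing}
Let $M$ and $N$ be tilting $P$-modules, and let $\eta$ be a dominant character of $P$. Then
\[
\Ext^n_{G/P}\bigl(\cL(M),\cL(N) \otimes \cO(\eta)\bigr)=0 \qquad \text{for $n>0$.}
\]
\end{prop}

\begin{proof}
Set $N':=\F_\eta \otimes N$. This module has an excellent filtration, by Theorem~\ref{thm:mathieu}. By~\eqref{eqn:P-B} and~\cite[Proposition~I.4.10]{jantzen}, the space under consideration is
\[
\Rder^n\Ind_B^G(M^* \otimes N') \cong H^n(B, M^* \otimes \F[G] \otimes N'),
\]
where $B$ acts on $\F[G]$ by right translations. For the action by right translations, $\F[G]$ is the union of an increasing sequence of finite dimensional $G$-submodules $V_i$ with good filtrations; see~\cite[Proposition~II.4.20]{jantzen}. Cohomology commutes with direct limits, so our space is
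\[
\varinjlim_i \Ext^n_B(M, V_i \otimes N').
\]
Each $V_i \otimes N'$ has an excellent filtration, by Lemma~\ref{lem:tensor}. Since $M$ is tilting, every term of the limit vanishes for $n>0$.
\end{proof}

\subsection{Generation}

For $w \in W$ we set, following Steinberg~\cite{steinberg},
\[
\mu_w := \sum_{s \in S, \ ws>w} \varpi_s, \qquad e_w := w\mu_w.
\]
The stabilizer $W_{\mu_w}$ of $\mu_w$ is generated by the $s \in S$ with $ws<w$. Hence $w$ is the longest element of $wW_{\mu_w}$. Let $\Sigma \subset W$ be the set of those $w$ such that $sw<w$ for all $s \in I$. It has $|W|/|W_I|$ elements. For $w \in \Sigma$ and $s \in I$ the root $w^{-1}\alpha_s$ is negative, so $e_w \in \bX_I^-$. We can therefore define a $G$-equivariant vector bundle on the $\Z$-scheme $G/P$ by
\begin{equation}
\label{eqn:def-T}
\cT := \bigoplus_{w \in \Sigma} \cL(\Til(e_w)).
\end{equation}

\begin{lem}
\label{lem:steinberg}
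For any $\lambda \in \bX_I^-$ there exist $w \in \Sigma$ and $\eta \in \bX^+$ such that $\lambda$ is the largest weight of $\Cost(\eta) \otimes \Til(e_w)_\F$.
\end{lem}

\begin{proof}
Write $\lambda=w\mu$ with $\mu \in \bX^+$ and $w$ of \emph{maximal} length. Let $s \in I$. If $\langle \lambda,\alpha_s^\vee \rangle<0$, then $w^{-1}\alpha_s$ is negative, so $sw<w$. If $\langle \lambda,\alpha_s^\vee \rangle=0$, then $sw\mu=\lambda$, so $sw<w$ by maximality. Thus $w \in \Sigma$. Maximality also shows that $s\mu \neq \mu$ for any $s \in S$ with $ws>w$. Hence $\eta:=\mu-\mu_w$ is dominant.

The weight $\lambda=w\eta+e_w$ occurs in $\Cost(\eta) \otimes \Til(e_w)_\F$. Let $\kappa=\kappa_1+\kappa_2$ be any weight of this module, where $\kappa_1$ is a weight of $\Cost(\eta)$ and $\kappa_2$ is a weight of $\Til(e_w)_\F$. Choose $y \in W$ such that $y^{-1}\kappa$ is dominant. We have $\kappa_1 \in \co(\eta)$, and $\kappa_2 \in \co(\mu_w)$ by Proposition~\ref{prop:construction}\eqref{it:filtration}. So both $\eta-y^{-1}\kappa_1$ and $\mu_w-y^{-1}\kappa_2$ are sums of positive roots. If one of these sums is nonzero, then $\kappa \in \coo(\mu)$, and hence $\kappa<\lambda$.

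Otherwise $\kappa=y\mu$ and $\kappa_2=y\mu_w$. By Proposition~\ref{prop:construction}\eqref{it:filtration}, $\kappa_2$ is then a weight of $\nabla(e_w)$. By Proposition~\ref{prop:schubert}\eqref{it:weights}, the coset $yW_{\mu_w}$ contains an element $\leq w$. Since $w$ is the longest element of $wW_{\mu_w}$, the set of elements $\leq w$ is stable under right multiplication by $W_{\mu_w}$. Hence $y \leq w$, and $\kappa=y\mu \leq w\mu=\lambda$.
\end{proof}

\begin{prop}
\label{prop:generator}
The bundle $\cT_\F$ is a generator on $(G/P)_\F$.
\end{prop}

\begin{proof}
Call a $P$-module $N$ \emph{generated} if $\cL(N)$ belongs to the thick subcategory of $\Db\Coh((G/P)_\F)$ generated by $\cT_\F$. We will show that every $P$-module is generated. This applies in particular to the powers of an ample character, which proves the proposition; see~\S\ref{ss:reminder}.

We argue by induction on the largest weight $\lambda$ of a nonzero $P$-module $N$. The set of weights of $N$ is $W_I$-stable, so $\lambda \in \bX_I^-$. By Lemma~\ref{lem:top-weight} there is a morphism of $B$-modules
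\[
N \to \nabla(\lambda) \otimes N_\lambda
\]
which is bijective on $\lambda$-weight spaces. It is a morphism of $P$-modules, by~\eqref{eqn:P-B}. Its kernel and cokernel have only weights $<\lambda$, so they are generated by induction. It follows that $N$ is generated if and only if $\nabla(\lambda)$ is.

This equivalence holds for every $P$-module with largest weight $\lambda$. It is therefore enough to find one such module which is generated. We take the module $\Cost(\eta) \otimes \Til(e_w)_\F$ of Lemma~\ref{lem:steinberg}. Since $\Cost(\eta)$ is a $G$-module, $\cL(\Cost(\eta))$ is a trivial vector bundle. So $\cL(\Cost(\eta) \otimes \Til(e_w)_\F)$ is a direct sum of copies of a direct summand of $\cT_\F$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm \ref{thm:main}}]
Let $\cT$ be the bundle~\eqref{eqn:def-T}. For every $\F$, the bundle $\cT_\F$ is associated with a tilting $P_\F$-module, by Proposition~\ref{prop:construction}. By Proposition~\ref{prop:vanishing}, the bundle $\cT^\vee \otimes \cT \otimes \cO(\eta)$ has no higher cohomology over any $\F$. Assertion (2) follows from Lemma~\ref{lem:coh-base-change}. Proposition~\ref{prop:generator} and Lemma~\ref{lem:gen-base-change} show that $\cT_R$ is a generator. Together with the case $\eta=0$ of (2), this proves (1).
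\end{proof}

\subsection{Examples}

In the following examples we use minimal sets of generators in the proof of Proposition~\ref{prop:construction}.

For the projective space $\mathbb{P}^n$, the weights $\mu_w$ with $w \in \Sigma$ are $0$ and the fundamental weights of $\mathrm{SL}_{n+1}$. These are minuscule, so no extension is needed. We obtain the direct sum of the exterior powers of the tautological quotient bundle, which is one of Beilinson's tilting bundles up to a twist.

For the Grassmannian of planes in a space of dimension $4$, one of the weights $e_w$ is the simple root which is not a root of the Levi factor. The corresponding costandard module gives the tangent bundle, which has a nonsplit extension by $\cO$ because $H^1(\Omega^1) \neq 0$. The lattice $\Til(e_w)$ gives the bundle of rank $5$ defined by this extension. Thus the costandard modules themselves would not give a tilting bundle.

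\section{Applications}
\label{sec:applications}

\subsection{Twisted forms}

Let $k$ be a field and let $X$ be a projective homogeneous variety of dimension $d$ over $k$, with canonical bundle $\omega_X$.

\begin{prop}
\label{prop:twisted}
There exists a tilting bundle $\cE$ on $X$ such that
\[
\Ext^n(\cE,\cE \otimes \omega_X^{-m})=0 \qquad \text{for all $n>0$ and $m \geq 0$.}
\]
\end{prop}

\begin{proof}
We may assume that the group $H$ acting on $X$ is simply connected. There is a finite separable extension $K/k$ over which $H$ is split and $X$ has a point. So there are compatible isomorphisms $H_K \cong G_K$ and $X_K \cong (G/P)_K$, for some $G$ and $P$ as in Theorem~\ref{thm:main}. Let $\cE$ be the direct image of $\cT_K$ under the finite \'etale morphism $X_K \to X$. Then
\[
\cE_{\overline{k}} \cong \bigoplus_{\sigma \colon K \to \overline{k}} \cT_\sigma,
\]
where $\sigma$ runs over the $k$-embeddings and $\cT_\sigma$ is the base change of $\cT_K$ along $\sigma$.

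Each $\cT_\sigma$ is an $H_{\overline{k}}$-equivariant bundle on $X_{\overline{k}}$. By construction there is a Borel subgroup $B_\sigma \subset H_{\overline{k}}$ such that the fiber of $\cT_\sigma$ at the unique $B_\sigma$-fixed point is a tilting $B_\sigma$-module. Now the costandard modules of a Borel subgroup are the spaces of sections of globally generated line bundles over its Schubert varieties. So the notion of a tilting module depends only on the group and on the Borel subgroup. Since Borel subgroups are conjugate, the property just stated for $B_\sigma$ holds for every Borel subgroup. Hence, under any one identification $X_{\overline{k}} \cong (G/P)_{\overline{k}}$ as above, $\cE_{\overline{k}}$ is the bundle associated with a tilting $P_{\overline{k}}$-module.

The bundle $\omega_X^{-1}$ is ample, so it corresponds to a dominant character. Proposition~\ref{prop:vanishing} gives the desired vanishing over $\overline{k}$, and hence over $k$. Finally, $\cE_{\overline{k}}$ is a generator because its summands $\cT_\sigma$ are. If $\Rder\Hom(\cE,\cF)=0$, flat base change gives $\Rder\Hom(\cE_{\overline{k}},\cF_{\overline{k}})=0$. Then $\cF_{\overline{k}}=0$, and so $\cF=0$.
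\end{proof}

\subsection{Global dimension and Rouquier dimension}

We keep the bundle $\cE$ of Proposition~\ref{prop:twisted}, and set $\Lambda:=\End(\cE)$. The following argument is that of~\cite{bf}.

\begin{proof}[Proof of Theorem~{\rm \ref{thm:homogeneous}}]
The algebra $\Lambda_{\overline{k}}$ has finite global dimension, see~\S\ref{ss:reminder}. Hence so does $\Lambda$, and $\Rder\Hom(\cE,-)$ is an equivalence from $\Db\Coh(X)$ to $\Db(\mathrm{mod}\,\Lambda)$. By Serre duality it sends $\cE \otimes \omega_X[d]$ to the injective cogenerator $\Lambda^*:=\Hom_k(\Lambda,k)$. Therefore
\[
\Ext^n_\Lambda(\Lambda^*,\Lambda) \cong \Ext^{n-d}(\cE,\cE \otimes \omega_X^{-1}).
\]
This space vanishes for $n>d$, by Proposition~\ref{prop:twisted}. It is nonzero for $n=d$, because $\omega_X^{-1}$ has nonzero sections. So $g:=\gldim\Lambda$ is at least $d$.

Choose a finite dimensional module $M$ with $\Ext^g_\Lambda(M,\Lambda) \neq 0$, and embed it in a finite direct sum $J$ of copies of $\Lambda^*$. The map $\Ext^g_\Lambda(J,\Lambda) \to \Ext^g_\Lambda(M,\Lambda)$ is surjective, since $\Ext^{g+1}_\Lambda$ vanishes. Thus $g \leq d$, and (1) is proved.

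The same argument gives $\gldim\Lambda_{\overline{k}}=d$. Over an algebraically closed field, the global dimension of a finite dimensional algebra equals its projective dimension as a bimodule~\cite{happel}. The latter is unchanged by field extension. So $\Lambda$ has a resolution of length $d$ by finitely generated projective bimodules. The bundle $\cE \boxtimes \cE^\vee$ is tilting on $X \times X$, with endomorphism algebra $\Lambda \otimes_k \Lambda^{\mathrm{op}}$. The associated equivalence sends the structure sheaf of the diagonal to the bimodule $\Lambda$. Transporting our resolution back to $X \times X$, we obtain (2).

Finally, the Rouquier dimension of $\Db(\mathrm{mod}\,\Lambda)$ is at most $\gldim\Lambda$, by~\cite[Proposition~2.6]{kk}. That of $\Db\Coh(X)$ is at least $d$, by~\cite[Theorem~7.17]{rouquier}.
\end{proof}

\subsection{Anticanonical cones}

Let $A$ be a normal Gorenstein domain. Following Van den Bergh~\cite{vdb}, a \emph{noncommutative crepant resolution} of $A$ is an algebra $\End_A(M)$, with $M$ a nonzero finitely generated reflexive module, which has finite global dimension and is maximal Cohen--Macaulay over $A$.

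\begin{prop}
\label{prop:nccr}
Let $X=(G/P)_\F$, and assume that $d=\dim X>0$. The ring $A=\bigoplus_{m \geq 0} H^0(X,\omega_X^{-m})$ is normal and Gorenstein, and it has a noncommutative crepant resolution.
\end{prop}

\begin{proof}
Let $q \colon Y \to X$ be the total space of $\omega_X$. The variety $Y$ is smooth with trivial canonical bundle, and $A=H^0(Y,\cO_Y)$ is normal. The morphism $Y \to \Spec A$ is projective, and is an isomorphism away from the vertex, which has codimension $d+1 \geq 2$.

Since $q$ is affine, $\mathcal{V}:=q^*\cT_\F$ is a generator. We have
\[
\Ext^n_Y(\mathcal{V},\mathcal{V}) \cong \bigoplus_{m \geq 0} \Ext^n_X(\cT_\F,\cT_\F \otimes \omega_X^{-m}),
\]
which vanishes for $n>0$ by Theorem~\ref{thm:main}. So $\mathcal{V}$ is tilting, and $\Gamma:=\End_Y(\mathcal{V})$ has finite global dimension.

The bundles $\cO_Y$ and $\mathcal{V}^\vee \otimes \mathcal{V}$ are self-dual and have no higher cohomology (for the first, by Kempf's theorem). If $\omega_A^\bullet$ is the dualizing complex of $A$, Grothendieck duality therefore gives
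\[
\omega_A^\bullet \cong A[d+1], \qquad \Rder\Hom_A(\Gamma,\omega_A^\bullet) \cong \Gamma[d+1].
\]
Thus $A$ is Gorenstein and $\Gamma$ is maximal Cohen--Macaulay, in particular reflexive. Let $M$ be the reflexive hull of $H^0(Y,\mathcal{V})$. The natural map $\Gamma \to \End_A(M)$ is a morphism of reflexive modules which is bijective away from the vertex. Hence it is an isomorphism.
\end{proof}

\appendix

\section{Base change}
\label{sec:appendix}

Here we record the facts used to pass between $\Z$ and the fields $\F$. The groups $B$ and $P$ are over $\Z$.

\subsection{Complexes of abelian groups}

\begin{lem}
\label{lem:complexes}
Let $K$ be a bounded complex of free abelian groups of finite rank.
\begin{enumerate}
\item
For $m \in \Z$, we have $H^n(K)=0$ for all $n>m$ if and only if $H^n(K \otimes \F)=0$ for all $n>m$ and all $\F$.
\item
If the cohomology of $K \otimes \F$ is concentrated in degree $0$ for all $\F$, then $K$ is homotopy equivalent to a free abelian group placed in degree $0$.
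\end{enumerate}
\end{lem}

\begin{proof}
The complex $K$ is a direct sum of shifts of $\Z$ and of complexes $\Z \xrightarrow{a} \Z$ with $a \neq 0$. For these both assertions are clear.
\end{proof}

\subsection{Cohomology of vector bundles}

\begin{lem}
\label{lem:coh-base-change}
Let $Y$ be a flat projective $\Z$-scheme, and let $\mathcal{V}$ be a vector bundle on $Y$ such that $H^n(Y_\F,\mathcal{V}_\F)=0$ for all $n>0$ and all $\F$. Then $H^0(Y,\mathcal{V})$ is free of finite rank. For every commutative ring $R$, the complex $\Rder\Gamma(Y_R,\mathcal{V}_R)$ is isomorphic to $H^0(Y,\mathcal{V}) \otimes R$.
\end{lem}

\begin{proof}
The object $\Rder\Gamma(Y,\mathcal{V})$ is represented by a complex $K$ as in Lemma~\ref{lem:complexes}, and $\Rder\Gamma(Y_R,\mathcal{V}_R) \cong K \otimes R$. Apply Lemma~\ref{lem:complexes}(2).
\end{proof}

Taking for $Y$ the quotient by $B$ of a standard parabolic subgroup, we obtain the corresponding statement for induction of $B$-lattices. In particular $\Rder\Ind_B^P(\Z)=\Z$. By the tensor identity, the first isomorphism in~\eqref{eqn:P-B} thus holds for $P$-lattices as well.

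\subsection{Extensions of lattices}

\begin{lem}
\label{lem:ext-base-change}
Let $M$ and $N$ be $P$-lattices. The groups $\Ext^n_P(M,N)$ are finitely generated. For $m \in \Z$, they vanish for all $n>m$ if and only if $\Ext^n_{B_\F}(M_\F,N_\F)=0$ for all $n>m$ and all $\F$.
\end{lem}

\begin{proof}
Let $U$ be the unipotent radical of $B$, and set $L:=M^* \otimes N$. Then
\[
\Ext^n_P(M,N) \cong H^n(B,L) \cong H^n(U,L)^T.
\]
These groups are the cohomology of the $T$-invariant part $K$ of the normalized Hochschild complex of $U$; see~\cite[\S\S I.4.14--I.4.16]{jantzen}. The term of degree $n$ of $K$ is $(L \otimes \mathfrak{m}^{\otimes n})^T$, where $\mathfrak{m} \subset \Z[U]$ is the augmentation ideal. The weight spaces of $\mathfrak{m}$ are free of finite rank, and its weights are nonzero sums of positive roots. So $K$ is a bounded complex of free abelian groups of finite rank. In the same way, $K \otimes \F$ computes $\Ext^\bullet_{B_\F}(M_\F,N_\F)$. We conclude using Lemma~\ref{lem:complexes}(1).
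\end{proof}

\subsection{Generators}

\begin{lem}
\label{lem:gen-base-change}
Let $\mathcal{V}$ be a vector bundle on a flat projective $\Z$-scheme $Y$. If $\mathcal{V}_\F$ is a generator for every $\F$, then $\mathcal{V}_R$ is a generator for every commutative ring $R$.
\end{lem}

\begin{proof}
The morphism $Y_R \to Y$ is affine, so its direct image functor is conservative. By adjunction we may therefore assume that $R=\Z$. Let $\cF \in \Dqc(Y)$ be such that $\Rder\Hom(\mathcal{V},\cF)=0$. For every $\F$ we have
\[
\Rder\Hom(\mathcal{V}_\F,\cF \lotimes_\Z \F) \cong \Rder\Hom(\mathcal{V},\cF) \lotimes_\Z \F=0,
\]
so that $\cF \lotimes_\Z \F=0$. Taking $\F$ of characteristic $p$, we see that each prime $p$ acts invertibly on $\cF$. Hence $\cF \cong \cF \otimes_\Z \mathbb{Q}$. Taking $\F$ of characteristic $0$, we see that this object vanishes.
\end{proof}

\end{document}
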